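\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bB}{\mathbb B}
\newcommand{\Zp}{{\mathbb Z_p}}
\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\newcommand{\CF}{\widehat{\overline F}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
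\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}

\title[Perfectoid towers via Higgs fields]{Perfectoid towers via Higgs fields of Banach representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth rigid space over a complete algebraically closed extension of $\Qp$. Consider a Galois tower over $X$, possibly ramified along a normal crossings divisor, whose group embeds into the units of a $p$-adic Banach algebra. The group may have infinite dimension. We prove that the tower is perfectoid wherever its Higgs field is injective. Over a connected curve, it is either nowhere perfectoid or perfectoid away from a discrete set of fibres. We deduce that the towers over the moduli space of curves defined by the mapping class group action on $p$-adic character varieties are generically perfectoid. For $p$-adic Lie groups, the theorem gives the sufficiency part of a conjecture of Rodr\'iguez Camargo.
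\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
A basic problem in $p$-adic geometry is to decide which towers of finite covers of a rigid space have a perfectoid limit. Scholze \cite{Sch15} proved this for Shimura varieties of Hodge type, and Hansen--Johansson \cite{HJ} extended his result to pre-abelian type. Abelian varieties and curves were treated in \cite{BGH}. These arguments go back to the geometry of abelian varieties.

A general answer should involve the Higgs field that the $p$-adic Simpson correspondence \cite{Fal} attaches to the tower. Following Pan \cite{Pan}, Rodr\'iguez Camargo constructed this field under the name \emph{geometric Sen operator}. He conjectured that a tower whose group is a $p$-adic Lie group is perfectoid exactly when this operator is nondegenerate \cite[Conj.~3.3.5]{RC}. Bellovin--Cai--Howe \cite{BCH} confirmed the conjecture over abelian varieties. He \cite{He} used Sen theory to prove perfectoidness of residue fields, in particular for all Shimura varieties. Qiu--Yu \cite{QY} studied the necessity of the condition.

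In this paper we obtain perfectoidness of rings of functions from the Higgs field, and we do not assume that the group is a Lie group. This allows groups that act analytically on a $p$-adic ball, such as the monodromy groups of non-abelian cohomology.

\subsection{Main result}
The notation is explained in \S\ref{conv}. In particular, $C$ is a complete algebraically closed extension of $\Qp$.

\subsubsection{Statement of main result}
Let $X$ be a smooth rigid space over $C$ of pure dimension $d\geq 1$, and let $D\subset X$ be a strict normal crossings divisor, possibly empty. A profinite group $G$ is \emph{of Banach type} if some open subgroup has a continuous injective homomorphism $\rho$ to the units of a $\Qp$-Banach algebra $\calA$. Examples are compact $p$-adic Lie groups and compact subgroups of $\GL_n(C)$.

A $G$-tower $\wt X$ over $(X,D)$ then has a Higgs field $\vartheta$, which sends logarithmic tangent vectors of $X$ to $\calA$-valued functions on the tower (Definition~\ref{def-higgs}). We call $\vartheta$ \emph{nondegenerate} at a point if it is injective on the logarithmic tangent space there. This is a Zariski open condition on $X$.

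\begin{thm}\label{main}
Let $G$ be of Banach type. Every $G$-tower $\wt X$ over $(X,D)$ is perfectoid over the open subset of $X$ where its Higgs field is nondegenerate.
\end{thm}

Theorem~\ref{local} is more precise: it exhibits affinoid perfectoid open subsets. By Ado's theorem, a compact $p$-adic Lie group has an open subgroup with a faithful finite-dimensional representation. So we get the following special case.

\begin{cor}\label{cor-lie}
Let $G$ be a compact $p$-adic Lie group. A pro-Kummer-\'etale $G$-torsor over $(X,D)$ is perfectoid if its geometric Sen morphism
\[(\mathrm{Lie}\,G)^\vee\otimes\widehat\calO_X\to\Omega^1_X(\log D)\otimes\widehat\calO_X(-1)\]
is surjective.
\end{cor}

\subsubsection{Curves and non-abelian level structures}
In dimension one, the vanishing of the Higgs field decides whether the tower is generically perfectoid.

\begin{thm}\label{thm-curve}
Let $X$ be a connected curve and let $G$ be of Banach type. If $\vartheta\neq0$, then $\wt X$ is perfectoid over the complement of a discrete subset of $X(C)$. If $\vartheta=0$, then no non-empty open subset of $\wt X$ is perfectoid.
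\end{thm}

In any dimension, nondegeneracy can be detected by the local monodromy along $D$.

\begin{thm}\label{thm-cusp}
Let $X$ be connected and let $G$ be of Banach type. Suppose that $d$ components of $D$ meet at a point whose inertia group in $G$ contains $\bZ_p^d$. Then $\wt X$ is perfectoid over a dense Zariski open subset of $X$ containing this point.
\end{thm}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$. Let $R$ be the ring generated by the trace functions on $\Hom(\pi_1\Sigma,\SL_2(\mathbb C))$. Fix a representation $\pi_1\Sigma\to\SL_2(\Zp)$ which is absolutely irreducible over $\Qp$, with character $y:R\to\Zp$. Let $Y$ be the set of homomorphisms $R\to\Zp$ congruent to $y$ modulo $p$.

For $k\geq 1$, let $\Delta_k$ be the group of mapping classes of level $3$ that fix every point of $Y$ modulo $p^k$. It has finite index, so it defines a finite cover $\calM_k$ of the moduli space of curves of genus $g$. We descend these covers to $\overline\bQ$ and regard them over $C$.

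\begin{thm}\label{thm-mg}
The tower $(\calM_k)_{k\geq1}$ is perfectoid over a dense Zariski open subset of $\calM_1$.
\end{thm}

\begin{rmk}
(1) For a general $y$, we know of no infinite $p$-adic Lie quotient of the group of this tower. Our proof of Theorem~\ref{thm-mg} uses an infinite-dimensional $\calA$.

(2) We do not treat arbitrary profinite groups. We do not decide what happens over the degeneracy locus of $\vartheta$, except in the second case of Theorem~\ref{thm-curve}. In Theorem~\ref{thm-mg}, we do not know whether this locus is empty.
\end{rmk}

\subsubsection{Strategy of the proof}
We compare $\wt X$ with the Kummer tower of a chart $T=(T_1,\dots,T_d)$, which has group $\Gamma=\bZ_p^d$. The compositum of the two towers has a perfectoid ring of functions $B$. To show that $B^\Gamma$ is perfectoid, it suffices to find, for every $m$, an element of norm close to $1$ whose trace under $\Gamma/p^m\Gamma$ is $1$.

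The nondegeneracy of $\vartheta$ gives functions $z_1,\dots,z_d\in B$ on which $\Gamma$ acts by translations. They show that the Kummer classes of the $T_i$ become divisible by about $p^n$ at the $n$-th level of the $G$-tower. The cup product of the divided classes is a function with large normalized trace. It remains to show that this trace is nearly as large as possible. That is a question about differents at the finitely many Shilov points.

The second step needs an almost sharp constant. We obtain it by filtering $G$ by means of a skewed lattice in $\calA$, chosen so that the image of $\vartheta$ is close to a $\Qp$-rational subspace.

\begin{rmk}
Several ingredients have precedents. Proposition~\ref{decomp} follows the method of Tate, Sen and Berger--Colmez \cite{Tate,Sen,BC08}. An analogue of the functions $z_i$ over a $p$-adic field occurs in \cite[\S4.4]{BC16}. Working near a rational subspace is the idea behind the anticanonical tower of \cite{Sch15}. The norm on differential forms in \S\ref{sec-fields} is the K\"ahler seminorm of \cite{Tem}.
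\end{rmk}

\subsection{Organization}
In \S\ref{sec-fields} we prove estimates for the residue fields at Shilov points. In \S\ref{sec-higgs} we construct the Higgs field. We prove the local form of Theorem~\ref{main} in \S\ref{sec-local} and globalize it in \S\ref{sec-global}. Theorems \ref{thm-curve}, \ref{thm-cusp} and \ref{thm-mg} are proved in \S\ref{sec-appl}.

\subsection{Conventions and Notations}\label{conv}
We normalize $|p|=p^{-1}$ and put $v=-\log_p|\cdot|$. We fix compatible primitive roots of unity $\zeta_{p^m}\in C$ and use them to drop Tate twists. Reduced affinoid algebras, and completions of their colimits, carry the spectral norm. We renormalize $\calA$ so that its norm is submultiplicative, takes values in $p^{\bZ}\cup\{0\}$, and has $|1|=1$. Then $\calA$ has an orthonormal basis. We write $\calA_B=\calA\widehat\otimes_{\Qp}B$.

A \emph{chart} on an affinoid $X=\Spa(A)$ is a map
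\[T=(T_1,\dots,T_d):X\to\Spa C\langle T_1,\dots,T_e,T_{e+1}^{\pm1},\dots,T_d^{\pm1}\rangle\]
which is a composite of rational embeddings and finite \'etale maps, and for which $D=\{T_1\cdots T_e=0\}$. Charts exist locally on $(X,D)$.

A \emph{$G$-tower} over $(X,D)$ is a system of finite normal covers $X_H\to X$, indexed by the open normal subgroups $H\subset G$, which over $X\setminus D$ form a compatible system of $G/H$-torsors. This is the same as a pro-Kummer-\'etale $G$-torsor \cite[\S4.2]{DLLZ}. The tower is \emph{affinoid perfectoid} over an affinoid open $U\subset X_H$ if the completion of $\varinjlim_{H'}\calO(U\times_{X_H}X_{H'})$ is a perfectoid $C$-algebra. It is \emph{perfectoid} if the preimages of such $U$ cover $|\wt X|=\varprojlim|X_H|$. We use almost purity \cite{Sch12} freely.

\section{Differential forms on Gauss fields}\label{sec-fields}

By a \emph{Gauss field} we mean a finite extension $F$ of the completion of a rational function field in $d$ variables over $C$ for the Gauss norm. By Noether normalization, the completed residue field at a Shilov point of a reduced $C$-affinoid of pure dimension $d$ is a Gauss field.

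We recall the following consequences of the stability and finiteness theorems of Grauert--Remmert \cite[\S5.3.2, \S6.4]{BGR}.
\begin{itemize}
\item We have $|F^\times|=|C^\times|$, and $\calO_{F'}$ is finite free over $\calO_F$ for every finite $F'/F$.
\item The ring $\calO_F$ is the completed local ring of a smooth formal $\calO_C$-scheme at a generic point of its special fibre.
\item Call $t_1,\dots,t_d\in\calO_F^\times$ \emph{coordinates} if they lift a separating transcendence basis of the residue field. Then $F$ is finite unramified over the closure of $C(t_1,\dots,t_d)$.
\end{itemize}
The completed module of differentials $\Omega_F^+$ of $\calO_F/\calO_C$ is free on the $\dlog t_j$. It defines a norm $\|\cdot\|_F$ on $\Omega_F=\Omega_F^+[1/p]$ and on $\bigwedge^d\Omega_F$. This norm does not increase when $F$ is enlarged, and $\|\dlog u\|_F\le1$ for all $u\in F^\times$.

\subsection{Traces and differents}
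For a finite extension $F'/F$, let $|p|^{\delta(F'/F)}$ be the operator norm of $\tr_{F'/F}$.

\begin{lem}\label{different}
For $\omega\in\bigwedge^d\Omega_F$ we have $\|\omega\|_{F'}=|p|^{\delta(F'/F)}\|\omega\|_F$. In particular, $\delta$ is additive in towers. Moreover, $\delta(F'/F)\le v([F':F])$. If $F'/F$ is Galois, then $\delta(F'F''/F'')\le\delta(F'/F)$ for every finite $F''/F$.
\end{lem}

\begin{proof}
The algebra $\calO_{F'}$ is finite free over $\calO_F$, and its fibres are fields. So it is a relative complete intersection, and its Dedekind different is the Fitting ideal of $\Omega_{\calO_{F'}/\calO_F}$ \cite[Appendix]{MR}. The former has valuation $\delta(F'/F)$. The latter is generated by the determinant of $\Omega_F^+\otimes\calO_{F'}\to\Omega_{F'}^+$. This proves the formula.

The first inequality follows from $\tr(1)=[F':F]$. For the second, view $\mathrm{Gal}(F'F''/F'')$ as a subgroup of $\mathrm{Gal}(F'/F)$. For $x\in F'$, let $x'$ be the sum of its conjugates over a set of right coset representatives. Then $\tr_{F'F''/F''}(x')=\tr_{F'/F}(x)$ and $|x'|\le|x|$.
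\end{proof}

\begin{lem}\label{normtrace}
Let $T_1,\dots,T_d\in F^\times$ with $\omega=\bigwedge_i\dlog T_i\ne0$. For every $x$ in the \'etale $F$-algebra $F[T_1^{1/p^m},\dots,T_d^{1/p^m}]$ of rank $p^{md}$, we have
\[|p^{-md}\tr(x)|\le|x|/\|\omega\|_F.\]
\end{lem}

\begin{proof}
On each factor $F'$ we have $\omega=p^{md}\bigwedge_i\dlog T_i^{1/p^m}$, so $\|\omega\|_{F'}\le|p|^{md}$. Now apply Lemma~\ref{different}.
\end{proof}

The next lemma bounds the different of a Kummer extension of exponent $p$.

\begin{lem}\label{kummer}
\begin{enumerate}
\item If $u_1,\dots,u_d\in F^\times$ and $\|\bigwedge_i\dlog u_i\|_F\le|p|^a$ with $0\le a\le1$, then
\[\delta\big(F(u_1^{1/p},\dots,u_d^{1/p})/F\big)\le d-\frac a{2d}.\]
\item Let $k\ge3$. Suppose $F'/F$ is generated by $p$-th roots of finitely many elements $u$ with $\|\dlog u\|_F\le|p|^k$. Then $\delta(F'/F)\le d\,p^{3-k}$.
\end{enumerate}
\end{lem}

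\begin{proof}
(1) We may assume $b=a/d>0$. By the theory of elementary divisors, after renumbering there are $f_i\in\calO_F$ with
\[\Big\|\dlog u_d-\sum_{i<d}f_i\dlog u_i\Big\|_F\le|p|^b.\]
Put $E=F(u_1^{1/p},\dots,u_{d-1}^{1/p})$. Then $\delta(E/F)\le d-1$ and $\|\dlog u_d\|_E\le|p|^b$.

Scale $u=u_d$ by a constant so that it is a unit. In coordinates $t$ of $E$, write
\[u\equiv\sum_\alpha t^\alpha w_\alpha^p\pmod p,\qquad \alpha\in\{0,\dots,p-1\}^d,\quad w_\alpha\in\calO_E.\]
Applying $t_j\partial/\partial t_j$ gives $|\sum_\alpha\alpha_jt^\alpha w_\alpha^p|\le|p|^b$ for all $j$. The $t_j$ reduce to a $p$-basis, so the norm of such a sum is the largest norm of its terms. Hence $|w_\alpha^p|\le|p|^b$ for $\alpha\ne0$. After dividing $u$ by $w_0^p$, we have $|u-1|\le|p|^b$.

Choose $\beta\in C$ with $|\beta^p|=\max(|u-1|,|p|)$. Then $(u^{1/p}-1)/\beta$ is a root of the monic polynomial $((1+\beta Z)^p-u)/\beta^p\in\calO_E[Z]$. The derivative at this root has valuation $1-(p-1)v(\beta)\le1-b/2$. So $\delta(E(u^{1/p})/E)\le1-b/2$, which proves (1).

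(2) Let $\varphi:F\to F[[x_1,\dots,x_d]]$ be the Taylor expansion $t_j\mapsto t_j+x_j$ in coordinates of $F$. It maps $\calO_F$ to $\calO_F[[x]]$. Write $\log(\varphi(u)/u)=\sum_{\alpha\ne0}a_\alpha x^\alpha$. The partial derivatives of this series have coefficients of norm at most $|p|^k$. So $v(a_\alpha)\ge k-\log_p|\alpha|$, where $|\alpha|=\sum_j\alpha_j$. With $s=p^{3-k}$, this gives
\[v(a_\alpha)+s|\alpha|\ge3+s|\alpha|-\log_p(s|\alpha|)\ge3.\]
Therefore $\varphi(u)/u$ has a $p$-th root on the closed polydisc of radius $r=|p|^s$.

It follows that the unique extension $\varphi:F'\to F'[[x]]$ takes values in functions on this polydisc. Its composite with the Gauss norm of radius $r$ is an absolute value extending that of $F$, so it is the absolute value of $F'$. Cauchy's inequality now gives $|\partial f/\partial t_j|\le|f|/r$ for all $f\in F'$. Applying this to coordinates of $F'$, we get $\|\bigwedge_jdt_j\|_{F'}\ge r^d$. We conclude by Lemma~\ref{different}.
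\end{proof}

\subsection{Kummer cocycles}
Let $G_F$ be the absolute Galois group of $F$. For $u\in F^\times$, define $\kappa_u:G_F\to\Zp$ by $\sigma(u^{1/p^m})=\zeta_{p^m}^{\kappa_u(\sigma)}u^{1/p^m}$. The following lemma is a quantitative form of the Hodge--Tate map.

\begin{lem}\label{recip}
For $u_1,\dots,u_r\in F^\times$, $a_1,\dots,a_r\in F$ and $x\in\CF$, we have
\[\Big\|\sum_ia_i\dlog u_i\Big\|_F\le\sup_{\sigma\in G_F}\Big|\sum_ia_i\kappa_{u_i}(\sigma)-(\sigma x-x)\Big|.\]
\end{lem}

\begin{proof}
Choose coordinates $t$. The completion $E$ of $F(t_1^{1/p^\infty},\dots,t_d^{1/p^\infty})$ is perfectoid. Let $\sigma_1,\dots,\sigma_d$ be the basis of its Galois group dual to the $\kappa_{t_j}$. The monomials $t^\alpha$ with $\alpha\in(\bZ[1/p]\cap[0,1))^d$ form an orthonormal $F$-basis of $E$. Let $P:E\to F$ be the projection to the constant term.

Let $f:G_F\to\CF$ be a continuous cocycle, and let $\lambda>1$. By almost purity, there is $b\in\CF$ with $|b|\le\lambda\sup|f|$ such that $f'(\sigma)=f(\sigma)-(\sigma b-b)$ is inflated from a cocycle with values in $E$. Put
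\[h(f)=\sum_jP(f'(\sigma_j))\dlog t_j\in\Omega_F.\]
This does not depend on $b$. The map $h$ is $F$-linear, kills coboundaries, and satisfies $\|h(f)\|_F\le\sup|f|$. So it is enough to show that $h(\kappa_u)=\dlog u$. This is clear for $u=t_j$, and we may assume that $u$ is a unit.

Let $\bB=\mathrm B_{\rm dR}^+(\CF)/\mathrm{Fil}^2$ and $\epsilon=(1,\zeta_p,\dots)$. The kernel of $\bB\to\CF$ is free over $\CF$ on the invariant element $[\epsilon]-1$. For $a\in F$, choose a lift $\tilde a\in\bB$ and put
\[\partial(a)=h\Big(\sigma\mapsto\frac{\sigma\tilde a-\tilde a}{[\epsilon]-1}\Big).\]
This is independent of the lift, and $\partial:F\to\Omega_F$ is a derivation. It kills $C$, whose elements have invariant lifts. It is bounded, because elements of $\calO_F$ lift to $\mathrm A_{\rm inf}$. The lift $[u^\flat]$ of a unit $u$ gives $\partial(u)=u\,h(\kappa_u)$. In particular, $\partial(t_j)=dt_j$. Hence $\partial=d$, and the claim follows.
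\end{proof}

\section{The Higgs field of a Banach representation}\label{sec-higgs}

In this section and the next, $X=\Spa(A)$ has a chart $T$. We assume that $\rho:G\to\calA^\times$ is continuous and injective, and that $|\rho(g)-1|\le|p|^5$ for all $g$. Thus $G$ is a metrizable pro-$p$ group. Construction~\ref{reduce} reduces the general case to this one.

\subsection{The compositum with the Kummer tower}

\begin{notation}\label{not-B}
Write $X_H=\Spa(A_H)$. Let $A_{H,m}$ be the normalization of $A_H[T_1^{1/p^m},\dots,T_d^{1/p^m}]$, and let $B$ be the completion of $\varinjlim_{H,m}A_{H,m}$. Let $\Gamma=\bZ_p^d$, with standard basis $\gamma_1,\dots,\gamma_d$ and coordinates $c=(c_1,\dots,c_d)$. Put $\Gamma_m=p^m\Gamma$. The group $G\times\Gamma$ acts continuously and isometrically on $B$, with
\[\gamma(T_i^{1/p^m})=\zeta_{p^m}^{c_i(\gamma)}T_i^{1/p^m}.\]
\end{notation}

By Abhyankar's lemma and purity of the branch locus, $A_{H,m}$ is finite \'etale over $A_{G,m}$ when $m$ is large in terms of $H$. The completion of $\varinjlim_mA_{G,m}$ is perfectoid. By almost purity, so are $B$ and $B^H$. The latter is the completion of $\varinjlim_mA_{H,m}$, and it is a finite \'etale $G/H$-Galois algebra over $B^G$ (cf.\ \cite[\S4]{Sch13}).

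When $A_{H,m}$ is \'etale over $A_{G,m}$, we may replace $(A,T,G,\Gamma,c)$ by $(A_{H,m},T^{1/p^m},H,\Gamma_m,c/p^m)$. This does not change $B$. We call it \emph{raising the level to $(H,m)$}.

\begin{lem}\label{measure}
Let $H\subset G$ be open and normal, and let $\lambda>1$. There is a $B$-valued measure $\mu$ on $H$, of total mass $1$ and norm at most $\lambda$, with $g(\mu(S))=\mu(gS)$ for $g\in H$. Consequently, every $x\in B$ lies within distance $\lambda\sup_{g\in H}|gx-x|$ of $B^H$.
\end{lem}

\begin{proof}
Choose open normal subgroups $H=H_0\supset H_1\supset\cdots$ with trivial intersection. By almost purity, there are $\alpha_j\in B^{H_{j+1}}$ with $\tr_{H_j/H_{j+1}}(\alpha_j)=1$ and $\prod_j|\alpha_j|\le\lambda$. Put $\mu(gH_j)=g(\alpha_0\cdots\alpha_{j-1})$. For the last assertion, use the invariant element $\int_Hg(x)\,d\mu(g)$.
\end{proof}

\subsection{Decompletion}

\begin{prop}\label{decomp}
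After raising the level to $(G,m)$ for large $m$, there are $M\in\calA_B$ with $|M-1|\le|p|^2$, and commuting $\theta_1,\dots,\theta_d\in\calA_A$ with $|\theta_i|\le|p|^3$, such that
\begin{equation}\label{eq-M}
g(M)=\rho(g)^{-1}M,\qquad\gamma(M)=M\exp\Big(\sum_ic_i(\gamma)\theta_i\Big)\qquad(g\in G,\ \gamma\in\Gamma).
\end{equation}
\end{prop}

\begin{proof}
Follow a Shilov point of $A$ up the Kummer tower, and let $|p|^{a_m}$ be the norm of $\bigwedge_i\dlog T_i^{1/p^m}$ at level $m$. Lemmas \ref{different} and \ref{kummer}(1) give $a_{m+1}\le a_m-\min(a_m,1)/2d$. So after raising the level, we may assume $\|\bigwedge_i\dlog T_i\|\ge|p|$ at all Shilov points of $A$.

For a finite order character $\chi$ of $\Gamma$, let $x\mapsto x_\chi$ be the $\chi$-isotypic projector on $\varinjlim_mA_{G,m}$. At a Shilov point, it has the form $x\mapsto T^\alpha p^{-md}\tr(T^{-\alpha}x)$. By Lemma~\ref{normtrace}, $|x_\chi|\le p|x|$. Hence every $x\in B^G$ is the convergent sum of its components $x_\chi$, and $x_1\in A$. Moreover, $|x|'=\sup_\chi|x_\chi|$ is a submultiplicative norm with $|x|\le|x|'\le p|x|$. Put $x^\perp=x-x_1$.

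Take $\mu$ as in Lemma~\ref{measure}, with $H=G$ and $\lambda=p$. Then $M_0=\int\rho\,d\mu$ satisfies $g(M_0)=\rho(g)^{-1}M_0$ and $|M_0-1|\le|p|^4$. The elements $U_j=M_0^{-1}\gamma_j(M_0)$ lie in $\calA_{B^G}$. They satisfy $|U_j-1|'\le|p|^3$ and $U_i\gamma_i(U_j)=U_j\gamma_j(U_i)$. With $\beta=\max_j|U_j^\perp|'$, the last relation gives
\[|(\gamma_i-1)U_j^\perp-(\gamma_j-1)U_i^\perp|'\le|p|^3\beta.\]

For each $\chi\neq1$, choose $i$ with $\chi(\gamma_i)\ne1$ and put $Z_\chi=(U_i)_\chi/(\chi(\gamma_i)-1)$. Since $|\chi(\gamma_i)-1|\ge|p|$, the sum $Z=\sum_{\chi\ne1}Z_\chi$ satisfies
\[|Z|'\le p\beta,\qquad|U_j^\perp-(\gamma_j-1)Z|'\le|p|^2\beta.\]
Replace $M_0$ by $M_0(1-Z)$. The new $U_j$ is $(1-Z)^{-1}U_j\gamma_j(1-Z)$, which lies within $|p|\beta$ of $(U_j)_1$. So the bound $|U_j-1|'\le|p|^3$ persists, and the new $\beta$ is at most $|p|\beta$. Iterating, we obtain $M$ for which all $U_j$ lie in $\calA_A$. They then commute, and we put $\theta_j=\log U_j$.
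\end{proof}

A further raising of the level to $(H,m)$ preserves \eqref{eq-M}, with $\theta_i$ replaced by $p^m\theta_i$.

\begin{dfn}\label{def-higgs}
Put $\vartheta_i=M\theta_iM^{-1}\in\calA_{B}$. These elements are $\Gamma$-invariant. The \emph{Higgs field} of $\rho$ is
\[\vartheta=\sum_i\vartheta_i\otimes\dlog T_i.\]
It is \emph{nondegenerate} at a point if the values of $\vartheta_1,\dots,\vartheta_d$ there are linearly independent over the completed residue field. Equivalently, the values of $\theta_1,\dots,\theta_d$ are linearly independent.
\end{dfn}

\begin{rmk}\label{rmk-intrinsic}
Let $G$ act on $\calA$ by left multiplication through $\rho$. By \eqref{eq-M}, the module $M\calA_A\subset\calA_B$ is a decompletion of this representation, on which $\gamma_i$ acts by $\exp(\vartheta_i)$. So left multiplication by $\vartheta$ is, up to sign, its geometric Sen operator in the sense of \cite[\S3.3]{RC}. It is shown there that this operator is independent of the chart and of the decompletion. It is also shown that, for a Lie group, it is induced through $d\rho$ by the morphism in Corollary~\ref{cor-lie}. Thus that corollary is a special case of Theorem~\ref{main}.

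The degeneracy locus is the zero set of the $d\times d$ minors of $(\theta_i)$ in an orthonormal basis of $\calA$. These minors lie in $A$, so the locus is Zariski closed. Being intrinsic, it descends along the finite covers used to reach the present setting.
\end{rmk}

\section{A local version of Theorem \ref{main}}\label{sec-local}

For a continuous linear map $\pi:\calA\to\bQ_p^d$, let $\pi(\vartheta)\in\mathrm M_d(B)$ be the matrix with columns $\pi(\vartheta_i)$. This section proves the following result.

\begin{thm}\label{local}
Suppose we are given $M$ and $\theta_i$ as in Proposition~\ref{decomp}, and that $\pi(\vartheta)\in\GL_d(B)$ for some $\pi$. Then $\wt X$ is affinoid perfectoid over $X$.
\end{thm}

The next lemma allows us to raise the level during the proof.

\begin{lem}\label{finitequot}
Let a finite group $\Delta$ act on a direct system $(A'_H)$ of reduced affinoid $C$-algebras with isometric transition maps. If the completed colimit $R'$ is perfectoid, then so is the completed colimit of the algebras $(A'_H)^\Delta$.
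\end{lem}

\begin{proof}
Averaging over $\Delta$ shows that the second algebra is $(R')^\Delta$. The invariants of a finite group acting on a perfectoid Tate ring are perfectoid \cite[Thm.~3.3.25]{KL}.
\end{proof}

\subsection{Linearizing the two actions}
The hypothesis forces $\pi$ to be surjective. Choose a linear section $s$ of $\pi$ and put $\pi'=\mathrm{id}-s\pi$, a projection onto $\ker\pi$. Write $\xi_g=\rho(g)-1$.

\begin{prop}\label{linear}
Let $k\ge3$. There is a norm $\|a\|=\max(|\pi a|,\nu|\pi'a|)$ on $\calA$, with $\nu\in p^{\bZ}$, such that the following holds after raising the level. There exist $\Theta\in\GL_d(A)$, $z\in B^d$ and a $\Gamma$-invariant $y\in(\ker\pi)\widehat\otimes B$ such that, for all $\gamma\in\Gamma$ and $g,g'\in G$:
\begin{enumerate}
\item $\gamma z=z+c(\gamma)$;
\item $|\Theta(gz-z)+\pi\xi_g|\le|p|^k\|\xi_g\|$;
\item $\nu\,|gy-y+\pi'\xi_g|\le|p|^k\|\xi_g\|$;
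\item $\|\xi_g\xi_{g'}\|\le|p|^k\min(\|\xi_g\|,\|\xi_{g'}\|)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K\ge1$ be a power of $p$ bounding the norms of $\pi$, $\pi'$, $s$ and $\pi(\vartheta)^{-1}$. Put $\nu=|p|^kK^{-2}$. Then
\begin{equation}\label{eq-norms}
\nu|a|\le\|a\|\le K|a|.
\end{equation}
Let $\eta>0$ be small; we fix it at the end. The constants implicit in $O(\cdot)$ below depend only on $K$.

We choose a level $(H,m)$, an element $N\in\calA\otimes A_{H,m}$ and a matrix $\Theta\in\GL_d(A_{H,m})$ such that
\[|MN-1|\le\eta,\qquad|\Theta-\pi(\vartheta)|\le\eta,\qquad|p|^m\le\eta,\qquad|\xi_g|\le\eta\ \text{ for }g\in H.\]
For $a\in B^d$ with $|a|\le K^2\eta$, write $\theta a=\sum a_i\theta_i$ and $\vartheta a=\sum a_i\vartheta_i$. Put
\[\Phi(a)=M\exp(-\theta a)N-1=\exp(-\vartheta a)MN-1.\]
Then $|\Phi(0)|\le\eta$, $\Phi(a)=O(\eta)$, and
\begin{equation}\label{eq-Phi}
\Phi(a)-\Phi(a')=-\vartheta(a-a')+O(\eta|a-a'|).
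\end{equation}
So for small $\eta$, the map $a\mapsto a+\pi(\vartheta)^{-1}\pi\Phi(a)$ is a contraction of the ball $|a|\le K^2\eta$. Let $z$ be its fixed point, which is the unique zero of $\pi\Phi$ in this ball. Put $y=\Phi(z)$.

For $\gamma\in\Gamma_m$, formula \eqref{eq-M} gives $\gamma(\Phi(z))=\Phi(\gamma z-c(\gamma))$. By uniqueness, $\gamma z-c(\gamma)=z$. Hence $\gamma y=y$.

For $g\in H$ we have $gy=\rho(g)^{-1}(1+\Phi(gz))-1$. Together with \eqref{eq-Phi}, this gives
\begin{equation}\label{eq-gy}
gy-y=-\xi_g-\vartheta(gz-z)+O\big(\eta\max(|\xi_g|,|gz-z|)\big).
\end{equation}
The left side is killed by $\pi$. So $gz-z=O(|\xi_g|)$, and then
\[\Theta(gz-z)+\pi\xi_g=O(\eta|\xi_g|).\]
Applying $\pi'$ to \eqref{eq-gy}, we get
\[gy-y+\pi'\xi_g=\pi'\big(\vartheta\,\pi(\vartheta)^{-1}\pi\xi_g\big)+O(\eta|\xi_g|).\]
The first term on the right has norm at most $K^2|\pi\xi_g|\le\nu^{-1}|p|^k\|\xi_g\|$.

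In view of \eqref{eq-norms}, properties (2), (3) and (4) hold on $H$ once $\eta$ is small in terms of $K$ and $k$. Finally, we raise the level to $(H,m)$ and replace $(z,\Theta)$ by $(p^{-m}z,p^m\Theta)$.
\end{proof}

\begin{notation}\label{not-Gn}
Fix $k$ with $2d^2p^{3-k}<1/4$, and apply Proposition~\ref{linear}. The unit ball of $\|\cdot\|$ decomposes under $(\pi,\pi')$ as $\Lambda=\bZ_p^d\oplus\Lambda'$. Put
\[G_n=\{g\in G:\|\xi_g\|\le|p|^n\}.\]
By (4), $G_n$ is an open normal subgroup, and $g\mapsto p^{-n}\xi_g$ defines a homomorphism
\[\ell_n:G_n\to\Lambda/p^k\Lambda.\]
Its reduction modulo $p$ has kernel $G_{n+1}$. The groups $G_n$ have trivial intersection. We write $A_n=A_{G_n}$ and $A_{n,m}=A_{G_n,m}$, and we put
\[\omega_{n,i}=p^{-n}\sum_j\Theta_{ij}\dlog T_j,\qquad\omega_n=\bigwedge_i\omega_{n,i}=p^{-nd}\det\Theta\cdot\bigwedge_j\dlog T_j.\]
\end{notation}

Raising the level to $(G,m)$ and replacing $(z,\Theta)$ by $(p^{-m}z,p^m\Theta)$ preserves (1)--(4), the groups $G_n$ and the forms $\omega_n$.

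\subsection{The estimate at Shilov points}

\begin{prop}\label{shilov}
Fix $m\ge0$. For all large $n$, we have $\|\omega_n\|\ge|p|^{1/4}$ at every Shilov point of $A_{n,m}$.
\end{prop}

\begin{proof}
By the preceding sentence, we may assume $m=0$. The Shilov points of $A_n$ are the points above the finitely many Shilov points of $A$, and $G$ is transitive on each fibre. So we may fix a Shilov point of $A$, with residue field $F$, and an extension $\iota:B\to\CF$ of $A\to F$.

This gives a homomorphism $G_F\to G\times\Gamma$, $\sigma\mapsto(g_\sigma,\gamma_\sigma)$, for which $\iota$ is equivariant. We have $c_j(\gamma_\sigma)=\kappa_{T_j}(\sigma)$. Let $F_n$ be the fixed field of the preimage of $G_n$. It is the residue field at the corresponding point of $A_n$.

By Kummer theory, the $d$ components of $\sigma\mapsto\pi\ell_n(g_\sigma)$ on $G_{F_n}$ are congruent modulo $p^k$ to $\kappa_{u_1},\dots,\kappa_{u_d}$, for some $u_i\in F_n^\times$. Put $x_i=p^{-n}\iota((\Theta z)_i)$. Parts (1) and (2) of Proposition~\ref{linear} give
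\[\Big|p^{-n}\sum_j\Theta_{ij}\kappa_{T_j}(\sigma)-\kappa_{u_i}(\sigma)-(\sigma x_i-x_i)\Big|\le|p|^k\qquad(\sigma\in G_{F_n}).\]
By Lemma~\ref{recip}, $\|\omega_{n,i}-\dlog u_i\|_{F_n}\le|p|^k$. Define $a_n$ by $\|\omega_n\|_{F_n}=|p|^{a_n}$. It follows that $0\le a_n<\infty$ and
\begin{equation}\label{eq-u}
\Big\|\bigwedge_i\dlog u_i\Big\|_{F_n}\le|p|^{\min(a_n,1)}.
\end{equation}

Next, let $\psi:\Lambda'\to\Zp$ be a linear form. Choose $u_\psi\in F_n^\times$ with $\kappa_{u_\psi}(\sigma)\equiv\psi\pi'\ell_n(g_\sigma)\pmod{p^k}$. We apply Lemma~\ref{recip} with $x=-p^{-n}\iota(\psi y)$. Part (3) of Proposition~\ref{linear} and the $\Gamma$-invariance of $y$ give
\begin{equation}\label{eq-upsi}
\|\dlog u_\psi\|_{F_n}\le|p|^k.
\end{equation}

The field $F_{n+1}$ is generated over $F_n$ by the $p$-th roots of the $u_i$ and of finitely many $u_\psi$. The number of the latter may grow with $n$, but Lemma~\ref{kummer}(2) does not depend on it. From \eqref{eq-u}, \eqref{eq-upsi} and Lemmas \ref{different} and \ref{kummer}, we get
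\[\delta(F_{n+1}/F_n)\le d-\frac{\min(a_n,1)}{2d}+dp^{3-k}.\]
As $\omega_{n+1}=p^{-d}\omega_n$, we conclude that
\[a_{n+1}=a_n-d+\delta(F_{n+1}/F_n)\le a_n-\frac{\min(a_n,1)}{2d}+dp^{3-k}.\]
The right side is an increasing function of $a_n$, whose iterates converge to its fixed point $2d^2p^{3-k}$. Hence $\limsup a_n\le2d^2p^{3-k}<1/4$.
\end{proof}

\subsection{Elements of trace one}

\begin{prop}\label{traceone}
Fix $m\ge0$. For all large $n$, there is $\alpha\in A_{n,m}$ with
\[|\alpha|\le p^{1/2},\qquad\sum_{\gamma\in\Gamma/\Gamma_m}\gamma(\alpha)=1.\]
\end{prop}

\begin{proof}
For $m'\ge m$, consider the normalized trace $p^{(m-m')d}\sum_{\gamma\in\Gamma_m/\Gamma_{m'}}\gamma$ from $A_{n,m'}$ to $A_{n,m}$. Spectral norms are attained at Shilov points, so Lemma~\ref{normtrace} bounds these maps uniformly in $m'$. They extend to a continuous map $\tau_m:B^{G_n}\to A_{n,m}$. Likewise we have $\tau_0:B^{G_n}\to A_n$, which is $\Gamma$-invariant and is the identity on $A_n$.

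Put $f=p^{(m-n)d}\det\Theta\in A^\times$, so that $\omega_n=f\bigwedge_j\dlog T_j^{1/p^m}$. For large $n$, Lemma~\ref{normtrace} and Proposition~\ref{shilov} give
\begin{equation}\label{eq-tau}
|f^{-1}\tau_m(x)|\le p^{1/4}|x|\qquad(x\in B^{G_n}).
\end{equation}

By Proposition~\ref{linear}(2), we have $|g(\Theta z)-\Theta z|\le|p|^n$ for $g\in G_n$. Using Lemma~\ref{measure}, write $\Theta z=z'+p^nz''$ with $z'\in(B^{G_n})^d$ and $|z''|\le p^{1/(4d)}$. Define
\[b_i(\gamma)=(\gamma-1)z''_i=p^{-n}\sum_j\Theta_{ij}c_j(\gamma)-(\gamma-1)(p^{-n}z'_i).\]
The first expression shows that $|b_i(\gamma)|\le p^{1/(4d)}$. The second shows that $b_i$ is a cocycle with values in $B^{G_n}$, cohomologous there to $p^{-n}\sum_j\Theta_{ij}c_j$.

Restrict these cocycles to $\bZ^d\subset\Gamma$. Let $w\in B^{G_n}$ be the value of $b_1\cup\dots\cup b_d$ on the fundamental cycle:
\[w=\sum_{\sigma\in S_d}\sgn(\sigma)\prod_{i=1}^d(\gamma_{\sigma(1)}\cdots\gamma_{\sigma(i-1)})\big(b_i(\gamma_{\sigma(i)})\big).\]
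Then $|w|\le p^{1/4}$. The image of $w$ in the coinvariants
\[B^{G_n}\Big/\sum_j(\gamma_j-1)B^{G_n}=\mathrm H^d(\bZ^d,B^{G_n})\]
depends only on the cohomology classes of the $b_i$. So it equals the image of $p^{-nd}\det\Theta$. Therefore $\tau_0(w)=p^{-nd}\det\Theta$.

Put $\alpha=f^{-1}\tau_m(w)$. Its trace is $f^{-1}p^{md}\tau_0(w)=1$, and $|\alpha|\le p^{1/2}$ by \eqref{eq-tau}.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
By Lemma~\ref{finitequot}, we may work at the level fixed in Notation~\ref{not-Gn}. We show that $S=B^\Gamma$ is the completion of $\varinjlim A_n$, and that it is perfectoid.

Given $x\in S$, choose $x'\in A_{n,m}$ close to $x$. After enlarging $n$, take $\alpha$ as in Proposition~\ref{traceone}. Then $x''=\sum_{\gamma\in\Gamma/\Gamma_m}\gamma(\alpha x')$ lies in $A_n$, and $|x-x''|\le p^{1/2}|x-x'|$. So $\varinjlim A_n$ is dense in $S$.

Let $\varpi=p^\flat\in C^\flat$, so that $B^{\flat\circ}/\varpi=B^\circ/p$. We claim that $\varpi^{1/2}$ kills $\mathrm H^1(\Gamma,B^\circ/p)$. A continuous cocycle $e$ factors through some $\Gamma/\Gamma_m$ and has $\Gamma_m$-invariant values. Let $\beta\in B^\circ/p$ be the class of $(\varpi^{1/2})^\sharp\alpha$, and put $b=\sum_{\gamma\in\Gamma/\Gamma_m}\gamma(\beta)e(\gamma)$. Then $b-\gamma b=\varpi^{1/2}e(\gamma)$, which proves the claim.

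Now let $e$ be a continuous cocycle with values in $B^{\flat\circ}$. By the claim, $\varpi^{1/2}e$ is the sum of a coboundary and $\varpi^{1/2}(\varpi^{1/2}e')$, for another continuous cocycle $e'$. Iterating, we see that $\varpi^{1/2}e$ is a coboundary. Frobenius is bijective on $B^{\flat\circ}$, so $\mathrm H^1(\Gamma,B^{\flat\circ})$ is killed by $\varpi^{1/(2p^j)}$ for every $j$. Hence
\[(B^{\flat\circ})^\Gamma\to(B^\circ/p)^\Gamma\]
is almost surjective.

For $a\in(B^{\flat\circ})^\Gamma$, both $a^\sharp$ and $(a^{1/p})^\sharp$ lie in $S^\circ$. Also, $S^\circ/p$ injects into $B^\circ/p$. So Frobenius on $S^\circ/p$ is almost surjective. As $C$ is algebraically closed, every element of $S^\circ$ is then a $p$-th power modulo $(\varpi^{1/2})^\sharp$. Using this twice, it is a $p$-th power modulo $p$. Thus the uniform Banach algebra $S$ is perfectoid. \qed

\section{Proof of Theorem \ref{main}}\label{sec-global}

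\begin{construction}\label{reduce}
Let $G$ be of Banach type, and suppose that $X$ has a chart $T$. Choose an open normal subgroup $H$ on which $\rho$ is defined and satisfies $|\rho-1|\le|p|^5$. For $H'\subset H$, let $X'_{H'}$ be the normalization of the cover of $X_{H'}$ obtained by adjoining $N$-th roots of the $T_i$.

By Abhyankar's lemma and purity, $T^{1/N}$ is a chart on $X'=X'_H$ for sufficiently divisible $N$. The $X'_{H'}$ form an $H$-tower over $X'$ as in \S\ref{sec-higgs}, and $X'_{H'}/\mu_N^d=X_{H'}$. Multiplying $N$ by a power of $p$, we may assume that $M$ and the $\theta_i$ exist over $X'$. The Higgs field of $\wt X$ is by definition that of this tower.
\end{construction}

We may assume that $X$ has a chart and that $\vartheta$ is nondegenerate everywhere. Apply Construction~\ref{reduce}, and let $B$ be the resulting perfectoid algebra. Fix $x\in|\wt X|$, and let $x_0$ be its rank one generization. The points of $\Spa(B)$ above $x_0$ form finitely many $\Gamma$-orbits.

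On each orbit, $\pi\mapsto\det\pi(\vartheta)$ is a non-zero polynomial function on the $\Qp$-vector space of continuous linear maps $\calA\to\bQ_p^d$. So we can choose one $\pi$ for which $\det\pi(\vartheta)$ is non-zero at all points above $x_0$. It is then non-zero above every generization of $x$.

The zero set of $\det\pi(\vartheta)$ is compact in the constructible topology. The generizations of $x$ are the points lying in all of its neighbourhoods. So there are an open normal $H'\subset H$ and a rational subset $U\subset X_{H'}$ containing the image of $x$, such that $\det\pi(\vartheta)$ has no zero above $U$.

Raise the level to $(H',m)$ for large $m$, and restrict to the preimage of $U$. This preimage has a chart, and $\pi(\vartheta)$ is invertible over it. By Theorem~\ref{local}, the tower over it is affinoid perfectoid. Its quotient by the finite group $\mu_{Np^m}^d$ is the original tower over $U$, which is therefore affinoid perfectoid by Lemma~\ref{finitequot}. \qed

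\section{Curves and non-abelian level structures}\label{sec-appl}

\subsection{Proof of Theorem \ref{thm-curve}}
If $\vartheta\ne0$, its zero locus is a proper Zariski closed subset by Remark~\ref{rmk-intrinsic}. So it is discrete, and Theorem~\ref{main} applies.

Suppose that $\vartheta=0$, and that the tower is affinoid perfectoid over some non-empty $U$. We may shrink $U$ so that it has a chart and avoids $D$. By almost purity, we may then pass to the finite \'etale cover of Construction~\ref{reduce}. So we may assume that $U=X$ and that $M$ exists. It is $\Gamma$-invariant, because $\theta_1=0$.

Put $G_n=\{g:|\xi_g|\le|p|^n\}$. Choose a Shilov point, and define $\iota$, $g_\sigma$ and $F_n$ as in the proof of Proposition~\ref{shilov}. The completion $E$ of $\bigcup_nF_n$ is a residue field of a perfectoid algebra, so it is a perfectoid field.

The group $G_{F_n}$ moves $\iota(M)^{-1}$ by at most $|p|^n$. Ax's theorem \cite{Ax} says that an element of $\CF$ which is moved by at most $\beta$ lies within $p^{p/(p-1)^2}\beta\le p^2\beta$ of $F_n$. Applying it in an orthonormal basis of $\calA$, we find $N\in\calA_{F_n}$ with $|\iota(M)N-1|\le|p|^{n-2}$. Then $x=-p^{-n}\iota(M)N$ satisfies
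\[|p^{-n}\xi_{g_\sigma}-(\sigma x-x)|\le|p|^{n-2}\qquad(\sigma\in G_{F_n}).\]

By Lemma~\ref{recip}, $F_{n+1}$ is generated over $F_n$ by $p$-th roots of elements $u$ with $\|\dlog u\|_{F_n}\le|p|^{n-2}$. Lemma~\ref{kummer}(2) gives $\delta(F_{n+1}/F_n)\le p^{5-n}$ for $n\ge5$. So for a coordinate $t$ of $F$, the norms $\|dt\|_{F_n}$ are bounded away from $0$. Hence $d/dt$ extends to a non-zero bounded derivation of $E$.

On the other hand, a bounded derivation of $E$ kills every element that has all $p$-power roots. Such elements span a dense subspace of the perfectoid field $E$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm-cusp}}
By Theorem~\ref{main} and Remark~\ref{rmk-intrinsic}, it is enough to show that $\vartheta$ is nondegenerate at the given point. Choose a chart in which this point has coordinates $T=0$, and apply Construction~\ref{reduce}. This replaces the inertia group by an open subgroup. Let $\tilde x$ be a $C$-point of $\Spa(B)$ above the point.

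The group $\Gamma$ fixes the image of $\tilde x$ in $\Spa(B^H)$, and $H$ acts simply transitively on the fibre over this image. So the stabilizer of $\tilde x$ in $H\times\Gamma$ is the graph of a homomorphism $\gamma\mapsto g_\gamma$. Its image is the inertia group, so it is injective by assumption.

Evaluating \eqref{eq-M} at $\tilde x$ gives
\[M(\tilde x)=\rho(g_{\gamma_i})^{-1}M(\tilde x)\exp(\theta_i(\tilde x)),\qquad\text{that is,}\qquad\vartheta_i(\tilde x)=\log\rho(g_{\gamma_i}).\]
These logarithms are linearly independent in $\calA$. So they are linearly independent over $C$ in $\calA_C$. \qed

\subsection{Proof of Theorem \ref{thm-mg}}
The ring $R$ is generated by finitely many trace functions $r_1,\dots,r_l$. The character variety $\operatorname{Spec}(R\otimes\bQ)$ is geometrically integral \cite{RBC}, and it is smooth at the irreducible character $y$. Put $x_j=(r_j-y(r_j))/p^s$. For large $s\ge5$, the $\Qp$-affinoid
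\[V=\{|x_1|\le1,\dots,|x_l|\le1\}\]
in the character variety is a polydisc. The map $R\to\calO(V)$ is injective, and $V(\Qp)\subset Y$.

Let $L\subset\calO(V)$ be the image of $\Zp\langle x_1,\dots,x_l\rangle$. Let $\calA=\End(\calO(V))$ be the algebra of bounded operators, normed by means of $L$.

An element of $\Delta_s$ acts on the $r_j$ by polynomials with integer coefficients, and it fixes $y$ modulo $p^s$. So it sends each $x_j$ to a polynomial in $x_1,\dots,x_l$ over $\Zp$ whose part of degree $i\geq1$ is divisible by $p^{s(i-1)}$. Hence $\Delta_s$ preserves $L$ and acts on each $L/p^kL$ through a finite group. Its closure $G$ in $\calA^\times$ is therefore a profinite group of Banach type.

An automorphism of $V$ that fixes $V(\Qp)$ pointwise is trivial. So the $G$-tower over $\calM_s$ is a quotient of $(\calM_k)_{k\ge s}$. By almost purity, it suffices to treat the $G$-tower.

Let $X$ be a smooth projective toroidal compactification of $\calM_s$ over the Deligne--Mumford compactification, with strict normal crossings boundary $D$. Here $d=3g-3$. Take a zero-dimensional stratum of $D$ above a maximally degenerate curve. Its local fundamental group has finite index in the group generated by the Dehn twists $\tau_1,\dots,\tau_d$ about a pants decomposition $\alpha_1,\dots,\alpha_d$. Choose $N\geq 1$ such that it contains all $\tau_i^N$ and $|\rho(\tau_i^N)-1|\le|p|^5$. By Theorem~\ref{thm-cusp}, it remains to show that the elements $\log\rho(\tau_i^N)$ are linearly independent over $\Qp$.

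Suppose that $\sum_ia_i\log\rho(\tau_i^N)=0$ with $a_j\ne0$. Choose a simple closed curve $\beta$ that meets $\alpha_j$ essentially and is disjoint from the other $\alpha_i$. Its trace function $r_\beta\in R$ is fixed by $\tau_i$ for $i\ne j$. So $\log\rho(\tau_j^N)$ kills $r_\beta$. Thus $\tau_j^N$ fixes $r_\beta$ on $V$, and hence in $R$.

This is impossible. Indeed, in a Fuchsian representation, the hyperbolic length of $\tau_j^{Nh}(\beta)$ tends to infinity with $h$.

So the $G$-tower is perfectoid outside a proper Zariski closed subset of $X$, which is algebraic by GAGA. We conclude by removing from $\calM_1$ the image of its intersection with $\calM_s$. \qed

\end{document}
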